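# The Chebotarev theorem for Anosov flows on covers of polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count closed orbits of an Anosov flow with a prescribed conjugacy class in a virtually nilpotent deck group. For every class we prove an asymptotic formula, whose order of magnitude is determined by the growth of the class inside the group. Fractional powers and logarithms occur. For central classes this is the asymptotic law conjectured by Katsuda, previously obtained only for hyperbolic surfaces. Conversely, if the deck group is not virtually nilpotent, the density of the trivial class decays faster than every power. We also prove full asymptotic expansions for finite classes, and local mixing on the cover.

## 1. Introduction

Let $\phi_t$ be a smooth transitive Anosov flow, with generator $X$, on a closed connected manifold $M$. Let $\tilde M\to M$ be a connected regular cover with deck group $\Gamma$. A closed orbit $\gamma$ has a length $\ell(\gamma)$ and a conjugacy class $\langle\gamma\rangle\subset\Gamma$.

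Fix a Hölder potential $V$ with pressure $h>0$ and equilibrium state $m_V$. The main case is $V=0$, where $h$ is the topological entropy. Put
$$\pi(T,\alpha)=\sum_{\gamma\text{ prime},\ \ell(\gamma)\le T,\ \langle\gamma\rangle=\alpha}e^{\int_\gamma V},\qquad \pi(T)=\sum_\alpha\pi(T,\alpha).$$
The Chebotarev problem asks for the asymptotics of $\pi(T,\alpha)$.

### Previous results

For finite $\Gamma$ the problem was solved by Parry–Pollicott [PP1] and Adachi–Sunada [AS]. For abelian $\Gamma$ it was solved by Phillips–Sarnak [PhS], Katsuda–Sunada [KS], Lalley [La], Pollicott [Po] and Sharp [Sh]. Full expansions in that case are in [PhS, An, PS2, Ko].

For torsion-free nilpotent $\Gamma$ of growth degree $d$, Katsuda [K2] gives an expansion with leading term $Ce^T/T^{1+d/2}$. His argument uses the Selberg trace formula and is confined to hyperbolic surfaces and central classes. He conjectured the law $Ce^{hT}/T^{1+d/2}$ for central classes of weak-mixing Anosov flows with vanishing winding cycle [K1, §1.4]. For general Anosov flows and amenable $\Gamma$, Dougall–Sharp [DS] determined the exponential growth rate of the trivial class.

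The missing tool has been a local limit theorem for nilpotent extensions of hyperbolic systems. For independent increments, such theorems are due to Alexopoulos [Al], Breuillard, Diaconis–Hough [DH], Hough [Ho] and Bénard–Breuillard [BB]. For dynamical cocycles, Gomez–Terhesiu [GT] recently treated the groups $\mathbb Z/2\ltimes\mathbb Z^k$. For local mixing on abelian covers see Oh–Pan [OP].

### New results

We use the following hypotheses.

- **(H1)** $\int\omega(X)\,dm_V=0$ for every closed 1-form $\omega$ whose periods factor through $\Gamma$.
- **(H2)** There is no $\tau\ne0$ and homomorphism $\chi:\Gamma\to S^1$ with $e^{i\tau\ell(\gamma)}=\chi(\langle\gamma\rangle)$ for all closed orbits $\gamma$.
- **(H3)** $\pi(T)=\operatorname{li}(e^{hT})+O(e^{hT}T^{-N})$ for every $N$.

Let $|g|$ be a word length on $\Gamma$ and $B(R)$ the ball of radius $R$. If $\Gamma$ is virtually nilpotent, $d$ denotes its growth degree and $\Gamma_0$ a torsion-free nilpotent normal subgroup of finite index. The constants below involve a strictly positive function $p$, constructed in §§6–7. It is a hypoelliptic heat kernel on the graded Lie group of $\Gamma_0$.

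**Theorem A.** *Assume (H1) and (H2), and let $\Gamma$ be virtually nilpotent. For every conjugacy class $\alpha$ there are a rational $a\ge0$ and an integer $b\ge0$ with $\#(\alpha\cap B(R))\asymp R^a(\log R)^b$, and*
$$\pi(T,\alpha)\sim C_\alpha\,\frac{e^{hT}}{hT}\,\frac{(\log T)^b}{T^{(d-a)/2}},\qquad C_\alpha>0.$$
*If $\alpha$ is finite, then $C_\alpha=|\alpha|\,p(0)/[\Gamma:\Gamma_0]$.*

**Theorem B.** *If moreover (H3) holds and $\alpha$ is finite, there are constants $c_j$ such that for every $N$*
$$\pi(T,\alpha)=\frac{e^{hT}}{hT^{1+d/2}}\Big(C_\alpha+\frac{c_1}T+\dots+\frac{c_N}{T^N}+O(T^{-N-1})\Big).$$

**Theorem C.** *If $\Gamma$ is not virtually nilpotent, then $\pi(T,\alpha)=O(e^{hT}T^{-N})$ for every finite class $\alpha$ and every $N$. None of (H1)–(H3) is needed.*

**Theorem D.** *Under the hypotheses of Theorem A, let $\tilde m$ be the lift of $m_V$. For $u,v\in C_c(\tilde M)$,*
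$$T^{d/2}\int u\cdot v\circ\phi_T\,d\tilde m\ \longrightarrow\ \frac{p(0)}{[\Gamma:\Gamma_0]}\int u\,d\tilde m\int v\,d\tilde m .$$

**Closed geodesics.** Take $V=0$ and any regular cover of a closed negatively curved manifold. Reversal of geodesics gives (H1). It also gives (H2): otherwise $e^{2i\tau\ell(\gamma)}=1$ for all $\gamma$, contradicting mixing. So the proportion of closed geodesics of length at most $T$ that lift to closed geodesics is asymptotic to $cT^{-d/2}$ if $\Gamma$ has polynomial growth of degree $d$. For every other $\Gamma$ it decays faster than any power.

**Examples.** Both groups below are quotients of the surface group of genus 3.

1. In the Engel group $\mathbb Z^3\rtimes\mathbb Z$ we have $d=7$. The class $\{(1,k,\binom k2):k\in\mathbb Z\}$ has growth $R^{3/2}$. Hence $\pi(T,\alpha)\sim Ce^{hT}T^{-15/4}$.
2. For upper unitriangular $4\times4$ integer matrices, $d=10$. The class of $I+E_{23}$ is $\{I+E_{23}+xE_{13}+yE_{24}+xyE_{14}\}$. Its growth is that of $\#\{|x|,|y|\le R^2,\ |xy|\le R^3\}\asymp R^3\log R$. Hence $\pi(T,\alpha)\sim Ce^{hT}T^{-9/2}\log T$.

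**On the hypotheses.** Suppose $0$ is interior to the set of winding cycles on $\operatorname{Hom}(\Gamma,\mathbb R)$. Following [Sh], take $V=\omega(X)$ of minimal pressure, with $\omega$ as in (H1). Then (H1) holds and the weight is constant on each class, so Theorem A also gives the unweighted count.

Hypothesis (H2) involves only the abelianization of $\Gamma$. It is necessary, since otherwise the lengths in each class lie in an arithmetic progression.

If (H2) fails, then after taking a power $\chi=e^{i\int\omega}$, and Livšic's theorem gives $u:M\to S^1$ with $Xu=i(\tau-\omega(X))u$. The class of $\omega+du/(iu)$ then has winding $\tau$ for every invariant probability measure. So (H2) holds for all flows without a global cross-section [Sc]. It also holds for weak-mixing flows satisfying (H1) when $b_1(M)\le1$.

Thus Theorem A proves the law conjectured in [K1] whenever this abelian obstruction is absent. We identify the constant as a heat kernel value, and do not address the zeta-function formula for it proposed there.

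Hypothesis (H3) does not involve the cover. For $V=0$ it holds for negatively curved surfaces [PS1]. Stoyanov's preprint [St] gives it for contact Anosov flows.

### Method

We prove an all-order local limit theorem without decomposing the regular representation. The transfer operator multiplies on the right, and its energy dissipation controls right differences (§3). Frequency cutoffs built from left translations commute with the operator. On the ball where the cocycle is concentrated, left differences are controlled by right differences. Together these facts eliminate all high frequencies (§5). Low frequencies are handled by a two-scale expansion (§6).

We borrow pseudo-Poincaré and Nash inequalities [CS], approximate eigenfunctions [Do], homogenization [BLP, Al], the frequency splitting of [DH], and Ruelle's comparison of periodic points with preimages.

A quantity is *negligible* if it is $O(n^{-N})$, or $O(T^{-N})$, for every $N$, uniformly in all free variables.

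## 2. The symbolic model

We use Bowen's coding by a Markov family of small size; see [Bo] and [PP2, Ch. 1–3, 9]. It provides a finite strongly connected directed graph. Let $\Sigma$ be its space of one-sided edge paths, $\sigma$ the shift, $o(x)$ the initial vertex of $x$, and $[u]$ the cylinder of a finite path $u$.

Let $|F|_\theta$ be the least constant such that $\|F(x)-F(y)\|\le|F|_\theta\theta^k$ whenever $o(x)=o(y)$ and $x,y$ share their first $k\ge0$ edges. Put $\|F\|_\theta=\|F\|_\infty+|F|_\theta$.

After adding coboundaries, the roof $r>0$ and the potential $f$ induced by $V-h$ lie in $C^\theta(\Sigma)$ for some $\theta<1$, and $\sum_{\sigma y=x}e^{f(y)}=1$. Write $r_n,f_n$ for Birkhoff sums. The Gibbs measure $\mu$ satisfies $\mu[u]\asymp e^{f_n(uz)}$ for $|u|=n$, and this is exponentially small in $n$.

Lifting the rectangles to $\tilde M$ gives edge labels $\psi(e)\in\Gamma$. We extend them multiplicatively to paths, and write $\psi(x)=\psi(x_0)$ and $\psi_n(x)=\psi(x_0)\cdots\psi(x_{n-1})$. A point with $\sigma^nx=x$ codes a closed orbit with
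$$\ell(\gamma)=r_n(x),\qquad \textstyle\int_\gamma(V-h)=f_n(x),\qquad \psi_n(x)\in\langle\gamma\rangle .$$
The coding is onto and bounded-to-one. It is a bijection on prime closed orbits outside proper closed invariant sets, which have smaller pressure. Non-primitive periodic points have exponentially small total weight. Define
$$\Lambda_\alpha=\sum_{\gamma\text{ prime},\,\langle\gamma\rangle=\alpha}\ell(\gamma)\,e^{\int_\gamma(V-h)}\,\mathrm{Dirac}_{\ell(\gamma)},$$
$$Z_w(g,T)=\sum_{n\ge1}\ \sum_{\sigma^nx=x,\ \psi_n(x)=g}r(x)\,e^{f_n(x)}\,w(T-r_n(x)).$$
Then, for bounded rapidly decreasing $w$,
$$(w*\Lambda_\alpha)(T)=\sum_{g\in\alpha}Z_w(g,T)+\text{negligible}.\tag{2.1}$$
Put $w_0(t)=e^{-ht}1_{t\ge0}$ and $\Psi(T)=e^{hT}(w_0*\Lambda_\alpha)(T)$. Partial summation gives
$$\pi(T,\alpha)=\Psi(T)/T+\int_0^T\Psi(t)\,t^{-2}\,dt.\tag{2.2}$$

We need three symbolic properties.

- **(G)** The $\Gamma$-cover of the graph is connected. Equivalently, every element of $\Gamma$ labels a closed, not necessarily directed, path at each vertex.
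- **(S1)** $\int\lambda\circ\psi\,d\mu=0$ for all $\lambda\in\operatorname{Hom}(\Gamma,\mathbb R)$.
- **(S2)** No $\tau\neq0$ and character $\chi$ satisfy $e^{i\tau r_n(x)}=\chi(\psi_n(x))$ whenever $\sigma^nx=x$.

Property (S1) restates (H1). Property (S2) follows from (H2), because every closed orbit has a bounded multiple coded by a periodic point.

Property (G) always holds (compare [Ad]). Call $x\in\tilde M$ good if its image in $M$ has dense forward and backward orbits. If $y$ lies on the weak stable or weak unstable leaf of a good point $x$, the two orbits cross the interior of a common lifted rectangle. All their codings visit that rectangle, so they lie in one component of the covering graph. By local product structure, nearby good points determine the same component. Good points are dense and $\tilde M$ is connected, so there is only one component.

## 3. Dissipation

In this section $\Gamma$ is arbitrary. It acts on $\ell^2(\Gamma)$ by left and right multiplication. For $F:\Sigma\to\ell^2(\Gamma)$ put
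$$\mathcal L_\tau F(x)=\sum_{\sigma y=x}e^{f(y)-i\tau r(y)}F(y)\psi(y),\qquad \mathcal M_\tau=\tfrac12(1+\mathcal L_\tau).$$
Using $\mathcal M_\tau$ avoids all questions of periodicity. The adjoint of $\mathcal L_\tau$ on $L^2(\mu;\ell^2)$ is the isometry $UF(x)=e^{i\tau r(x)}F(\sigma x)\psi(x)^{-1}$. Expanding the square gives
$$\|\mathcal M_\tau F\|_2^2\le\|F\|_2^2-\tfrac14\|F-UF\|_2^2.\tag{3.1}$$
Since $\psi$ is locally constant and acts unitarily, the usual distortion estimates apply to $\mathcal L_\tau^n$. Taking binomial averages, we get
$$\|\mathcal M_\tau^nF\|_\theta\le C(1+|\tau|)\|F\|_\theta,\qquad \|\mathcal M_\tau^nF\|_\infty\le C\|F\|_2+C\big(\tfrac{1+\theta}2\big)^n|F|_\theta.\tag{3.2}$$

For $u\in\ell^2(\Gamma)$ let $\nabla u=(us-u)_s$, where $s$ runs over the generators. For an integer $L\ge1$ put
$$\mathcal D_L(F)=L\|F-UF\|_2+\theta^L|F|_\theta .$$

**Lemma 1.** *The following hold with constants independent of $F$, $L$ and $\tau$.*

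(a) $\|\nabla F\|_2\le C\mathcal D_L(F)+C|\tau|\,\|F\|_2$.

(b) *Under (S2), $|\tau|\,\|F\|_2\le C_A\mathcal D_L(F)$ for $|\tau|\le A$.*

(c) *Under (H3), $\|F\|_2\le C_\eta|\tau|^\eta\,\mathcal D_L(F)$ for $|\tau|\ge1$ and every $\eta>0$.*

*Proof.* Normalize $\|F\|_2=1$. We may assume that $\Delta=\mathcal D_L(F)$ is small. Since $\|F-U^LF\|_2\le\Delta$,
$$\int\sum_{|u|=L}e^{f_L(uz)}\big\|F(uz)-e^{i\tau r_L(uz)}F(z)\psi(u)^{-1}\big\|^2d\mu(z)\le\Delta^2 .$$
For each vertex $a$ fix $z_a$ with $o(z_a)=a$. The weights $e^{f_L(uz_a)}$ sum to $1$, and are comparable to $e^{f_L(uz)}$ when $o(z)=a$. So for some path $u$ ending at $a$, the squared norm above has integral at most $C\Delta^2$ over $\{o(z)=a\}$. On this set define
$$H(z)=r_L(uz)-r_L(uz_a),\qquad v_a=e^{-i\tau r_L(uz_a)}F(uz_a)\psi(u).$$
Then $\|H\|_\theta\le C$. Since $\|F(uz)-F(uz_a)\|\le\Delta$,
$$\|F-e^{-i\tau H}v_{o(\cdot)}\|_2\le C\Delta.\tag{3.3}$$

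Put $r'=r+H-H\circ\sigma$. Inserting (3.3) into $\|F-UF\|_2\le\Delta$ gives, for each edge $e:a\to a'$,
$$\int_{[e]}\|v_a\psi(e)-e^{i\tau r'}v_{a'}\|^2d\mu\le C\Delta^2 .$$
Hence all $\|v_a\|=1+O(\Delta)$. Choose $z_e\in[e]$ where the integrand is at most its mean. Let $c(e)=e^{i\tau r'(z_e)}$, viewed also as a function on $\Sigma$. Then
$$\|v_a\psi(e)-c(e)v_{a'}\|\le C\Delta,\qquad\|e^{i\tau r'}-c\|_2\le C\Delta,\qquad|c(e)-1|\le C|\tau|.\tag{3.4}$$

(a) By (G), each generator $s$ labels a fixed closed path at $a$. Following this path in (3.4) gives $\|v_as-v_a\|\le C(\Delta+|\tau|)$. Now use (3.3).

(b) Otherwise there is a sequence of examples with $\Delta/|\tau|\to0$. Put $k=\lceil1/|\tau|\rceil$, so that $k\Delta\to0$. Along a subsequence, $k\tau\to\tau_*\ne0$, $c^k\to c_*$, and $H$ converges uniformly. By (3.4) and continuity, $e^{i\tau_*r'}=c_*$ everywhere for the limiting $r'$.

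Extend $c$ and $c_*$ multiplicatively to undirected paths. If a closed path $u$ has $\psi(u)=1$, then (3.4) gives $|c(u)-1|\le C_u\Delta$, so $c_*(u)=1$. By (G), there is a character $\chi$ with $c_*=\chi\circ\psi$ on closed paths. This contradicts (S2).

(c) Let $E$ be the number of edges. Take $S=S_0|\tau|^{\eta}$ with $S_0$ large, and $Q=\lceil S^3\rceil$. Dirichlet's theorem gives $1\le k\le Q^E$ with $|c(e)^k-1|\le2\pi/Q$ for all $e$. Thus $q=|e^{ik\tau r'}-1|$ satisfies
$$\int q\,d\mu\le C(Q^E\Delta+Q^{-1}),\qquad|q|_\theta\le Ck|\tau|\le S^{C(\eta)}.$$
By the Gibbs property,
$$\frac1n\sum_{\sigma^nx=x}e^{f_n(x)}|e^{ik\tau r_n(x)}-1|\le\sum_{\sigma^nx=x}e^{f_n(x)}q(x)\le C\int q\,d\mu+C\theta^n|q|_\theta .$$
Summing over $n\asymp S$ gives
$$\sum_{\gamma\text{ prime},\ S<\ell(\gamma)\le S+7}e^{\int_\gamma(V-h)}|e^{ik\tau\ell(\gamma)}-1|\le CSQ^E\Delta+C_\eta S^{-2}.$$
By (H3) and integration by parts, the left side is $\int_S^{S+7}|e^{ik\tau t}-1|\,dt/t+O_\eta(S^{-2})$. This is at least a constant times $1/S$. Hence $\Delta\ge C^{-1}S^{-3E-2}$, and $\eta$ was arbitrary. ∎

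**Lemma 2.** *Let $\|K_0\|_\theta$ be bounded, let $|\tau|$ be at most a fixed power of $n$, and put $K_k=\mathcal M_\tau^kK_0$ and $L=\lceil\log^2n\rceil$. Suppose that for some fixed $\kappa>0$ and all $k\le n$,*
$$\|K_k\|_2\le Cn^{1/2-\kappa}\mathcal D_L(K_k)+\text{negligible}.$$
*Then $\|K_n\|_\infty$ is negligible.*

*Proof.* By (3.2), $\theta^L|K_k|_\theta$ is negligible. So for large $n$, (3.1) gives
$$\|K_{k+1}\|_2^2\le(1-n^{\kappa-1})\|K_k\|_2^2+\text{negligible}.$$
Thus $\|K_{\lfloor n/2\rfloor}\|_2$ is negligible. Apply the second bound in (3.2). ∎

**Proof of Theorem C.** Comparing $u$ with the average of its right translates by $B(R)$ gives
$$\|u\|_{\ell^2}\le R\|\nabla u\|+|B(R)|^{-1/2}\|u\|_{\ell^1}.$$
By Gromov's theorem in the form of [DW], $|B(R)|/R^N\to\infty$ for every $N$.

Take $\tau=0$ and $R=n^{1/4}$, and let $K_0$ be constantly equal to the point mass at $1\in\Gamma$. Each $K_k(x)$ has $\ell^1$ norm one. So Lemmas 1(a) and 2 show that $\|K_n\|_\infty$ is negligible.

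Since $\mathcal L_0^nK_0\le C\sqrt n\,K_{2n}$, the measure $\mu\{\psi_n=g\}$ is negligible. By the Gibbs property, so is $\sum_{\sigma^nx=x,\,\psi_n(x)=g}e^{f_n(x)}$. Hence $Z_{w_0}(g,T)$ is negligible. Apply (2.1) and (2.2). ∎

## 4. Nilpotent coordinates and moments

From now on $\Gamma$ is virtually nilpotent, and (S1) and (S2) hold. For functions on $\Sigma\times\Gamma\times\mathbb R$ define
$$\mathcal LF(x,g,t)=\sum_{\sigma y=x}e^{f(y)}F\big(y,\,g\psi(y)^{-1},\,t-r(y)\big),$$
$$\mathcal M=\tfrac12(1+\mathcal L),\qquad\mathcal R=\sum_{n\ge0}\mathcal L^n=\tfrac12\sum_{n\ge0}\mathcal M^n .$$
The Fourier transform in $t$, written $F\mapsto\hat F_\tau$, turns $\mathcal M$ into $\mathcal M_\tau$.

Let $\mathcal F_A$ be the space of $F$ with $\hat F_\tau=0$ for $|\tau|>A$, for which all the norms
$$\|F\|_{(k)}=\max_{j\le k}\sup_{g,t}\,(1+|g|+|t|)^k\,\|\partial_t^jF(\cdot,g,t)\|_\theta$$
are finite. Put $I(F)=\sum_g\iint F\,d\mu\,dt$. In estimates involving $F\in\mathcal F_A$, each implied constant is at most $C\|F\|_{(k)}$, with $C$ and $k$ independent of $F$.

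**Reduction to $\Gamma_0$.** Choose coset representatives $s_c$ for $c\in\Gamma/\Gamma_0$, and write $g=g_0s_c$. This identifies $\Sigma\times\Gamma$ with $\Sigma'\times\Gamma_0$. Here $\Sigma'$ is the path space of the finite covering graph, with labels $\psi'(e,c)=s_c\psi(e)s_{c\psi(e)}^{-1}$ and measure $\mu\times\text{uniform}$. The operator $\mathcal L$ is unchanged. By (G), the new graph is strongly connected and satisfies (G).

For a homomorphism $\lambda$ from $\Gamma_0$ to an abelian group, the transfer $\lambda^\sharp(g)=\prod_c\lambda(s_cgs_{cg}^{-1})$ is a homomorphism on $\Gamma$. Applying (S1) to $\lambda^\sharp$ gives (S1) for $\Sigma'$. If $(\tau,\chi)$ violated (S2) for $\Sigma'$, then multiplying over the lifts of each periodic orbit would show that $([\Gamma:\Gamma_0]\tau,\chi^\sharp)$ violates (S2) for $\Sigma$.

*Until Theorem 7 we therefore assume $\Gamma=\Gamma_0$.*

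**Coordinates** (see [CG, Gu]). Let $G$ be the Malcev completion of $\Gamma$. Take a Malcev basis $\mathbf e_1,\dots,\mathbf e_D$ of $\Gamma$ adapted to the lower central series of $G$, with weights $d_i$. The map $x\mapsto\mathbf e_1^{x_1}\cdots\mathbf e_D^{x_D}$ identifies $(\mathbb R^D,\mathbb Z^D)$ with $(G,\Gamma)$, and
$$(xy)_j=x_j+y_j+q_j(x,y).\tag{4.1}$$
Here $q_j$ is a polynomial of weighted degree at most $d_j$, and $q_j(x,0)=q_j(0,y)=0$. We have $d=\sum d_i$ and $|g|\asymp\|g\|:=\max|g_i|^{1/d_i}$.

On $G\times\mathbb R=\mathbb R^{D+1}$ give the last coordinate weight one, and let $d_*$ be the largest weight. For real $\varepsilon\neq0$ put
$$\delta_\varepsilon z=(\varepsilon^{d_i}z_i)_i,\qquad y*_\varepsilon z=\delta_\varepsilon\big(\delta_\varepsilon^{-1}y\cdot\delta_\varepsilon^{-1}z\big).$$
The law $*_\varepsilon$ is polynomial in $\varepsilon$. The limit $*_0$ is the graded group law, whose Lie algebra is generated in weight one.

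Put $\rho_\varepsilon(a)\varphi(z)=\varphi(\delta_\varepsilon a*_\varepsilon z)$, so that $\rho_\varepsilon(aa')=\rho_\varepsilon(a')\rho_\varepsilon(a)$. Let $\bar r=\frac12\int r\,d\mu$. For a test function $\varphi$ on $\mathbb R^{D+1}$, the functions
$$W_n(x)=\sum_g\int\mathcal M^nF(x,g,t)\ \rho_\varepsilon(g,t-n\bar r)\varphi\ dt\tag{4.2}$$
satisfy $W_{n+1}=\mathcal N[\varepsilon]W_n$, where
$$\mathcal N[\varepsilon]W(x)=\tfrac12\rho_\varepsilon(1,-\bar r)W(x)+\tfrac12\sum_{\sigma y=x}e^{f(y)}\rho_\varepsilon\big(\psi(y),r(y)-\bar r\big)W(y).$$

The *step* is the random element equal to $(1,-\bar r)$ or to $(\psi(y),r(y)-\bar r)$, each with probability $\frac12$, where $y$ has law $\mu$. Its weight-one coordinates have mean zero, by (S1) and the choice of $\bar r$.

The operator $\mathcal N_0=\mathcal N[0]$ acts only on $x$. Let $\Pi$ denote integration against $\mu$. By the Ruelle–Perron–Frobenius theorem, $\mathcal N_0^n-\Pi$ decays exponentially on $C^\theta$.

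**Lemma 3.** *Let $F\in\mathcal F_A$ and $\eta>0$. Uniformly in $x$ and $k\le n$, the mass of $|\mathcal M^kF(x,\cdot,\cdot)|$ on $\{|g|+|t-k\bar r|>n^{1/2+\eta}\}$ is negligible.*

*Proof.* Let $\mathcal P_m$ be the polynomials of weighted degree at most $m$. On $C^\theta\otimes\mathcal P_m$ write $\mathcal N[1]=\mathcal N_0+\mathcal B$. By (4.1), $\mathcal B$ lowers the degree by at least one. The part lowering it by exactly one is linear in the weight-one coordinates of the step. So $\Pi\mathcal B\Pi$ lowers it by at least two.

Expand $\mathcal N[1]^k$ as a sum of products $\mathcal N_0^{k_0}\mathcal B\mathcal N_0^{k_1}\cdots\mathcal B\mathcal N_0^{k_j}$ with $j\le m$. Split each $\mathcal N_0^{k_i}$ into $\Pi$ and an exponentially small remainder. Between successive factors $\Pi$ the degree drops by at least two, so a nonzero term has at most $m/2+1$ such factors. Summing over $k_0+\dots+k_j=k-j$ gives $\|\mathcal N[1]^k\|\le C_mn^{m/2}$.

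Apply this to (4.2), with $F$ replaced by $\sup_x|F|$ and $\varphi=\sum_iz_i^{m/d_i}$, where $m$ is a large multiple of $2\,d_*!$. Evaluate at $z=0$ and use Markov's inequality. ∎

## 5. High frequencies

**Lemma 4.** *Let $F\in\mathcal F_A$, $K_k=\mathcal M_\tau^k\hat F_\tau$ and $0<\eta<1$. Then $\sum_gK_n(x,g)e^{-i\xi\cdot g}$ is negligible, uniformly over $|\tau|\le A$ and $\xi\in[-\pi,\pi]^D$ satisfying*
$$\max\big(|\tau|n^{1/2},\ \max_i|\xi_i|n^{d_i/2}\big)\ge n^\eta .$$

*Proof.* If $|\tau|\ge n^{\eta-1/2}$, Lemmas 1(b) and 2 show that $K_n(x)$ is negligible in $\ell^2$. By Lemma 3 and polynomial growth, it is negligible in $\ell^1$.

Otherwise put
$$\kappa=\eta/(4d_*),\qquad R_0=n^{1/2+\kappa/d_*},\qquad R_1=n^{1/2+2\kappa}.$$
Choose $i$ maximizing $\Theta=|\xi_i|R_1^{d_i}$, so that $\Theta\ge n^\eta$. Choose an integer $m\ge1$ with $1\le|m\xi_i|\le\pi$, and put $b=\mathbf e_i^m$. Then $m\le\pi R_1^{d_i}/\Theta$, and so $\|b\|\le Cn^{1/2-2\kappa}$.

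*Step 1: left differences are controlled by right differences.* The $j$-th coordinate of $g^{-1}bg$ is a polynomial in $(g,b)$ of weighted degree at most $d_j$. It vanishes when $b$ is the identity. So for $|g|\le2R_0$,
$$|g^{-1}bg|\le CR_0(\|b\|/R_0)^{1/d_*}\le R':=Cn^{1/2-\kappa/d_*}.$$
Let $u$ be supported in $B(R_0)$. Then $u(g)-u(bg)=0$ unless $|g|\le2R_0$. For such $g$ we have $gB(R')\subset bgB(2R')$. Comparing $u(g)$ and $u(bg)$ with the values of $u$ on $gB(R')$ gives
$$|u(g)-u(bg)|^2\le\frac2{|B(R')|}\sum_{y\in B(2R')}\big(|u(g)-u(gy)|^2+|u(bg)-u(bgy)|^2\big).$$
Sum over $g$. Using $\|uy-u\|\le|y|\,\|\nabla u\|$ and $|B(2R')|\le C|B(R')|$, we obtain
$$\|bu-u\|\le CR'\|\nabla u\|.\tag{5.1}$$

*Step 2: a cutoff commuting with the dynamics.* Let $\beta(z)=\sum_k\beta_kz^k$ be smooth on $S^1$, equal to $1$ near $z=1$, and supported in $|\arg z|\le\frac12$. Put $K_k'=(1-\beta(b))K_k$, where $b$ acts by left multiplication. Left and right multiplications commute, so $K_k'=\mathcal M_\tau^kK_0'$. The spectral theorem gives $\|K_k'\|_2\le C\|bK_k'-K_k'\|_2$.

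By Lemma 3 and the rapid decay of the coefficients of $\beta$, the function $K_k'(x)$ has negligible $\ell^1$ mass outside $B(R_0)$ for $k\le n$. So (5.1) and Lemma 1(a),(b) give
$$\|K_k'\|_2\le CR'\,\mathcal D_L(K_k')+\text{negligible}.$$
By Lemma 2, $K_n'(x)$ is negligible in $\ell^2$, hence in $\ell^1$. Up to a negligible error, the sum in the lemma therefore equals
$$\sum_{|g|\le R_0}K_n(x,g)\sum_k\beta_k\,e^{-i\xi\cdot(b^kg)}.\tag{5.2}$$

*Step 3: the inner sum is negligible.* By (4.1),
$$\xi\cdot(b^kg)=\xi\cdot g+km\xi_i+P(k),\qquad P(k)=\sum_{j:\,d_j>d_i}\xi_j\,q_j(b^k,g).$$
As a polynomial in $k$, $q_j(b^k,g)$ has coefficients $O(mR_0^{d_j-d_i})$. By the choice of $i$, $m|\xi_j|\le\pi R_1^{d_i-d_j}$. So the coefficients of $P$ are $O(R_0/R_1)=O(n^{-\kappa})$.

Replace $e^{-iP(k)}$ by $\sum_{l<N}(-iP(k))^l/l!$. This changes the inner sum in (5.2) by $O(n^{-N\kappa})$. What remains is a combination of the sums $\sum_k\beta_kk^le^{-ikm\xi_i}$. All of these vanish, because $\beta$ is zero near $e^{-im\xi_i}$. Since $K_n(x)$ is bounded in $\ell^1$, the lemma follows. ∎

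## 6. Low frequencies

Let $\varepsilon=\pm n^{-1/2}$. Allowing both signs will later remove the half-integer powers. For $F\in\mathcal F_A$ and $x\in\Sigma$, define a complex measure of bounded total variation on $\mathbb R^{D+1}$ by
$$\Xi_\varepsilon(\varphi)=\sum_g\int\mathcal M^nF(x,g,t)\,\varphi\big(\delta_\varepsilon(g,t-n\bar r)\big)\,dt=W_n(x)(0).$$
Let $\mathcal S$ be the Schwartz space.

**Lemma 5.** *There are continuous bilinear maps $Q_j:\mathcal F_A\times\mathcal S\to C^\theta(\Sigma)$ such that, for every $N$ and both signs of $\varepsilon$,*
$$\Xi_\varepsilon(\varphi)=\sum_{j<N}\varepsilon^jQ_j(F,\varphi)(x)+O\big(|\varepsilon|^N\|\varphi\|_{\mathcal S,N}\big),$$
*where $\|\cdot\|_{\mathcal S,N}$ is some Schwartz seminorm. Moreover $Q_0(F,\varphi)=I(F)\int\varphi\,d\nu_1$, where $(\nu_s)$ is the convolution semigroup for $*_0$ with generator*
$$\mathcal A=\sum_{d_i=d_k=1}a_{ik}X_iX_k+Y.\tag{6.1}$$
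*Here the $X_i$ are the basic right-invariant fields of weight one, $Y$ is a right-invariant field of weight two, and $(a_{ik})$ is symmetric and positive semidefinite.*

*Proof.* Taylor's formula gives $\rho_\varepsilon(a)\sim\sum\varepsilon^jD_j(a)$ on $\mathcal S$. The $D_j(a)$ are differential operators with coefficients polynomial in $(a,z)$, and the remainders grow polynomially in $a$. Hence, on $C^\theta(\Sigma;\mathcal S)$,
$$\mathcal N[\varepsilon]\sim\sum\varepsilon^j\mathcal N_j,\qquad W_0\sim\sum\varepsilon^jW_{0,j}.$$

*The generator.* Write $\rho_\varepsilon(a)$ as the exponential of a right-invariant field for $*_\varepsilon$. This gives
$$D_1(a)=\sum_{d_i=1}a_iX_i,\qquad D_2(a)=\tfrac12D_1(a)^2+Y(a)+\sum_{d_i=1}a_iX_i'.$$
Here $Y(a)$ is right-invariant of weight two for $*_0$, and the fields $X_i'$ come from the dependence of $*_\varepsilon$ on $\varepsilon$.

The step is centered, so $\Pi\mathcal N_1\Pi=0$ and the $X_i'$ disappear from $\Pi\mathcal N_2\Pi$. Let $J$ be $1-\Pi$ followed by the inverse of $1-\mathcal N_0$ on $\ker\Pi$, and put
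$$\mathcal A=\Pi\mathcal N_2\Pi+\Pi\mathcal N_1J\mathcal N_1\Pi .$$
This has the form (6.1) with real coefficients, once commutators are absorbed into $Y$.

To see that $(a_{ik})\ge0$, replace $\rho_\varepsilon(a)$ by the scalar $\exp(i\varepsilon\sum_{d_k=1}\xi_ka_k)$. By second-order perturbation theory, the resulting operator has an eigenvalue $1-\varepsilon^2\sum a_{ik}\xi_i\xi_k+O(\varepsilon^3)$. Its modulus is at most one.

So $\mathcal A$ generates a diffusion. Its coordinates are polynomials in iterated Brownian integrals and have all moments. Therefore $e^{s\mathcal A}\varphi(z)=\int\varphi(y*_0z)\,d\nu_s(y)$ is a continuous operator on $\mathcal S$, smooth in $s\ge0$.

*The formal solution.* We seek $W_l\sim\sum_j\varepsilon^j\big(u_j(\varepsilon^2l)+v_j(l)\big)$. Here $u_j(s)$ is to be smooth and $v_j(l)$ exponentially decaying, both with values in $C^\theta(\Sigma;\mathcal S)$. Terms with negative index are zero. The equations are
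$$\sum_{k\ge0}\frac{\partial_s^ku_{j-2k}}{k!}=\sum_{i\ge0}\mathcal N_iu_{j-i},\qquad v_j(l+1)=\sum_{i\ge0}\mathcal N_iv_{j-i}(l),\qquad u_j(0)+v_j(0)=W_{0,j}.$$

Put $\bar u_j=\Pi u_j$. Applying $1-\Pi$ to the first equation expresses $u_j-\bar u_j$ as $J\mathcal N_1\bar u_{j-1}$ plus terms determined by $\bar u_0,\dots,\bar u_{j-2}$. Its $\Pi$-component holds automatically at indices $0$ and $1$. At index $j+2$ it reads
$$\partial_s\bar u_j=\mathcal A\bar u_j+(\text{terms determined by }\bar u_0,\dots,\bar u_{j-1}).\tag{6.2}$$

Suppose all terms of index less than $j$ are known. Then $(1-\Pi)u_j$ is known, and the third equation fixes $(1-\Pi)v_j(0)$. The sequence $v_j$ decays exponentially if we choose
$$\Pi v_j(0)=-\sum_{l\ge0}\sum_{i\ge1}\Pi\mathcal N_iv_{j-i}(l).$$
The third equation now fixes $\bar u_j(0)$, and Duhamel's formula solves (6.2). In particular $u_0(s)=I(F)e^{s\mathcal A}\varphi$.

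*The error.* Truncate the series at $j<N+2$. For $l\le n$, the truncation satisfies the recursion and the initial condition up to $O(|\varepsilon|^{N+2})$, in the supremum norm over $(x,z)$. The operator $\mathcal N[\varepsilon]$ does not increase that norm. So the error after $n=\varepsilon^{-2}$ steps is $O(|\varepsilon|^N)$. Take $Q_j(F,\varphi)(x)=u_j(1)(x)(0)$. ∎

## 7. The local limit and renewal theorems

Put $\theta'=\sqrt\theta$.

**Theorem 6 (local limit theorem).** *The distributions $Q_j(F,\cdot)(x)$ are Schwartz functions $Q_jF(x;\cdot)$. The maps $Q_j:\mathcal F_A\to C^{\theta'}(\Sigma;\mathcal S)$ are continuous. For $\varepsilon=\pm n^{-1/2}$, uniformly in $(x,g,t)$,*
$$n^{(d+1)/2}\mathcal M^nF(x,g,t)=\sum_{j<N}\varepsilon^j\,Q_jF\big(x;\delta_\varepsilon(g,t-n\bar r)\big)+O(|\varepsilon|^N).$$
*The density $q$ of $\nu_1$ is everywhere positive.*

*Proof.* Let $\Omega_\varepsilon=\delta_\varepsilon^{-1}([-\pi,\pi]^D\times[-A,A])$. For every $\eta>0$, Lemmas 3 and 4 give two facts:

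(i) $\Xi_\varepsilon$ has negligible mass on $|z|\ge n^\eta$;

(ii) $\hat\Xi_\varepsilon(\zeta)$ is negligible for $\zeta\in\Omega_\varepsilon$ with $|\zeta|\ge n^\eta$.

*Regularity.* Let $\varphi_{y,\zeta}(z)=e^{-i\zeta\cdot z-|z-y|^2}$. A tempered distribution is a Schwartz function exactly when its values on the $\varphi_{y,\zeta}$ decay rapidly in $\lambda=|(y,\zeta)|$. These decay bounds control its Schwartz seminorms [Gr, §11.2].

Fix $B\ge2$ and take $n=\lceil\lambda^{2B}\rceil$. Then $\Xi_\varepsilon(\varphi_{y,\zeta})$ is negligible, by (i) if $|y|\ge\lambda/2$ and by (ii) if $|\zeta|\ge\lambda/2$. Suppose $Q_0,\dots,Q_{j-1}$ are known to be Schwartz. Lemma 5 with $N=j+1$ gives
$$Q_j(F,\varphi_{y,\zeta})=O(|\varepsilon|\lambda^k)=O(\lambda^{k-B}),$$
with $k$ independent of $B$. So $Q_jF(x;\cdot)$ is Schwartz, uniformly in $x$.

If $x,x'$ share $l$ edges, the difference of the two values on $\varphi_{y,\zeta}$ is $O(\theta^l(1+\lambda)^{k'})$ for a fixed $k'$. It is also rapidly decreasing in $\lambda$. The geometric mean of these bounds gives $\theta'$-Hölder continuity into $\mathcal S$.

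*The expansion.* Put $y=\delta_\varepsilon(g,t-n\bar r)$. By Fourier inversion on $\mathbb Z^D\times\mathbb R$, the left side of the asserted formula is
$$(2\pi)^{-D-1}\int_{\Omega_\varepsilon}\hat\Xi_\varepsilon(\zeta)e^{i\zeta\cdot y}d\zeta .$$
Choose $\beta\in\mathcal S$ with $\hat\beta$ compactly supported and equal to $1$ on the unit ball. By (ii), for small $\eta$ we may insert $\hat\beta(n^{-\eta}\zeta)$ at negligible cost. The result is $\Xi_\varepsilon(\varphi)$, where $\varphi(z)=n^{\eta(D+1)}\beta(n^\eta(y-z))$.

If $|y|>2n^\eta$, this is negligible by (i), and so are the values $Q_jF(x;y)$. If $|y|\le2n^\eta$, choose $\eta=\eta(N)$ so small that $\|\varphi\|_{\mathcal S,N+1}\le C|\varepsilon|^{-1}$. Apply Lemma 5 to order $N+1$. The difference $Q_j(F,\varphi)(x)-Q_jF(x;y)$ is negligible because $Q_jF$ is Schwartz. This proves the expansion.

*Positivity.* We now know that $\nu_1$ has a Schwartz density. Its weight-one marginal is Gaussian with covariance $2(a_{ik})$, so $(a_{ik})$ is positive definite. The $X_i$ generate the Lie algebra. By Chow's theorem and the Stroock–Varadhan support theorem, $\nu_{1/2}$ has full support. Its density is a rescaling of $q$, so it is positive on a dense open set. Since $\nu_1=\nu_{1/2}*\nu_{1/2}$, we get $q>0$ everywhere. ∎

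Define
$$p(y)=\bar r^{\,d/2}\int_{\mathbb R}q(\delta_{\sqrt{\bar r}}\,y,u)\,du .$$
This positive Schwartz function is the time-one heat kernel of the projection of $\mathcal A/\bar r$ to the graded group of $\Gamma_0$. We now return to virtually nilpotent $\Gamma$.

**Theorem 7 (renewal theorem).** *There are continuous linear maps $P_{j,c}:\mathcal F_A\to C^{\theta'}(\Sigma;\mathcal S(\mathbb R^D))$ such that, for $\varepsilon=\pm T^{-1/2}$ and uniformly in $x$ and $g=g_0s_c$,*
$$T^{d/2}\,\mathcal RF(x,g,T)=\sum_{j<N}\varepsilon^jP_{j,c}F(x;\delta_\varepsilon g_0)+O(|\varepsilon|^N).$$
*They satisfy $P_{j,c}\mathcal L=P_{j,c}$ and $P_{0,c}F=I(F)\,p\big/\big([\Gamma:\Gamma_0]\int r\,d\mu\big)$.*

*Proof.* By the reduction in §4 we may take $\Gamma=\Gamma_0$. The index in $P_{0,c}$ comes from normalizing the measure on $\Sigma'$.

In $\mathcal R=\frac12\sum\mathcal M^n$, the terms with $n\le T/(2\max r)$ are negligible, because $F$ decays rapidly in $t$. To the other terms apply Theorem 6, to a sufficiently high order. Put $u=\varepsilon(T-n\bar r)$ and $y=\delta_\varepsilon g$. The main terms with $|u|>T^{1/8}$ have negligible sum.

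For the remaining terms, $\pm n^{-1/2}=\varepsilon\omega$ with $\omega=(\bar r/(1-\varepsilon u))^{1/2}$. The $j$-th main term is
$$|\varepsilon|^{d+1}\varepsilon^j\,\omega^{d+1+j}\,Q_jF\big(x;\delta_\omega(y,u)\big).$$
Expanding in powers of $\varepsilon u$ and collecting terms gives
$$|\varepsilon|^{d+1}\Big(\sum_{k<N}\varepsilon^kS_k(x;y,u)+O\big(|\varepsilon|^N(1+|u|)^{-2}\big)\Big).$$
Each $S_k$ is obtained from the $Q_jF$ by differential operators with polynomial coefficients, independently of the sign of $\varepsilon$.

As $n$ varies, $u$ runs through a progression of spacing $|\varepsilon|\bar r$. By Poisson summation, the sum of $S_k$ is $(|\varepsilon|\bar r)^{-1}\int S_k\,du$ up to a negligible error. This proves the expansion and the formula for its leading term.

The coefficients are unique, because $\delta_\varepsilon\mathbb Z^D$ becomes dense as $\varepsilon\to0$. Since $\mathcal R\mathcal LF=\mathcal RF-F$, it follows that $P_{j,c}\mathcal L=P_{j,c}$. ∎

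## 8. Periodic orbits and conjugacy classes

**Proposition 8.** *Let $\hat w\in C_c^\infty(\mathbb R)$. There are $p_{j,c}\in\mathcal S(\mathbb R^D)$, with $p_{0,c}=(\int w)\,p/[\Gamma:\Gamma_0]$, such that for $\varepsilon=\pm T^{-1/2}$ and uniformly in $g=g_0s_c$,*
$$T^{d/2}Z_w(g,T)=\sum_{j<N}\varepsilon^jp_{j,c}(\delta_\varepsilon g_0)+O(|\varepsilon|^N).$$

*Proof.* Let $F(x,g,t)=r(x)1_{g=1}w(t)$. For each path $v$ of length $m$, choose $x_v\in[v]$ and put $F_v=\mathcal L^m(1_{[v]}F)$. Explicitly,
$$F_v(x,g,t)=e^{f_m(vx)}\,r(vx)\,1_{g=\psi(v)}\,w(t-r_m(vx))$$
when $vx$ is a path, and $F_v=0$ otherwise. So $\|F_v\|_{(k)}\le C_km^k\mu[v]$.

For $n\ge m$, the points of $[v]$ fixed by $\sigma^n$ correspond bijectively to the points $y\in[v]$ with $\sigma^ny=x_v$. Corresponding points share $n+m$ edges. They have the same $\psi_n$, and their values of $r$, $r_n$ and $f_n$ differ by $O(\theta^m)$. With $m=\lceil\log^2T\rceil$ we get, for every Schwartz $w$ and every $N$,
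$$Z_w(g,T)=\sum_{|v|=m}\mathcal RF_v(x_v,g,T)+O\Big(T^{-N}\sup_t\,(1+|t|)^{N+2}\big(|w(t)|+|w'(t)|\big)\Big).\tag{8.1}$$

Apply Theorem 7 to each $F_v$, with one extra order to absorb the powers of $m$. This gives the expansion with coefficients
$$p^{(m)}_{j,c}=\sum_{|v|=m}P_{j,c}F_v(x_v;\cdot).$$
Since $\mathcal LF_v=\sum_eF_{ve}$ and $P_{j,c}\mathcal L=P_{j,c}$,
$$p^{(m+1)}_{j,c}-p^{(m)}_{j,c}=\sum_{v,e}\big(P_{j,c}F_{ve}(x_{ve};\cdot)-P_{j,c}F_{ve}(x_v;\cdot)\big).$$
In each Schwartz seminorm this is $O(m^k\theta'^m)$ for some $k$. So $p^{(m)}_{j,c}$ may be replaced by its limit at negligible cost. Finally, $\sum_vI(F_v)=I(F)=\int r\,d\mu\int w$. ∎

A conjugacy class of $\Gamma$ is a finite union of orbits under conjugation by $\Gamma_0$. Each has the form $Os_c$ with $O\subset\Gamma_0=\mathbb Z^D$.

**Lemma 9.** *There are a rational $a\ge0$, an integer $b\ge0$ and a nonzero positive measure $\nu_O$ such that $\#\{x\in O:\|x\|\le R\}\asymp R^a(\log R)^b$, and*
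$$R^{-a}(\log R)^{-b}\sum_{x\in O}\varphi(\delta_{1/R}x)\longrightarrow\int\varphi\,d\nu_O\qquad(\varphi\in\mathcal S).$$

*Proof.* Conjugation by $s_c$ extends to an automorphism $\vartheta$ of $G$. Let $G$ act on itself by $u\cdot x=ux\vartheta(u)^{-1}$. Then $O=\Gamma_0\cdot x_*$ for some $x_*\in\Gamma_0$.

The stabilizer $G_*$ of $x_*$ is the fixed group of $u\mapsto x_*\vartheta(u)x_*^{-1}$, an automorphism preserving $\Gamma_0$. So $G_*$ is connected and rational, and $G_*\cap\Gamma_0$ is cocompact in it [CG, §5.1].

Take a bounded fundamental domain $\Omega$ for $G/\Gamma_0$. It has volume one. Define a measure $\lambda$ by
$$\lambda(\varphi)=\int_\Omega\sum_{x\in O}\varphi(u\cdot x)\,du .$$
By unfolding, $\lambda$ is the image of an invariant measure on $G/G_*$. By [CG, §1.2], it is therefore a constant multiple of the image of Lebesgue measure on some $\mathbb R^k$ under a polynomial map.

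The maps $y\mapsto\delta_{1/R}(u\cdot\delta_Ry)$ and their inverses tend to the identity, locally uniformly in $y$ and uniformly in $u\in\Omega$. This follows from the polynomial dependence of $*_\varepsilon$ on $\varepsilon$. With $K_R=\{\|x\|\le R\}$ we obtain, for large $R$,
$$\lambda(K_{R/2})\le\#(O\cap K_R)\le\lambda(K_{2R}).$$
For $\varphi\in C_c(\mathbb R^D)$ we also obtain, with $C$ depending on $\varphi$,
$$\sum_{x\in O}\varphi(\delta_{1/R}x)=\lambda(\varphi\circ\delta_{1/R})+o\big(\lambda(K_{CR})\big).\tag{8.2}$$

For a box $E$, the quantity $\lambda(\delta_RE)$ is a constant times the finite volume of a semialgebraic family of sets. By Comte–Lion–Rolin [CLR], such a volume is a polynomial in globally subanalytic functions of $R$ and their logarithms. By Puiseux expansion, it is either eventually zero or asymptotic to $c'R^{a'}(\log R)^{b'}$, with $c'>0$, $a'\in\mathbb Q$ and $b'\in\mathbb Z_{\ge0}$.

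Let $(a,b)$ be the exponents for $E=K_1$. For any box $E$, the ratio $\lambda(\delta_RE)/(R^a(\log R)^b)$ is bounded, so it converges. Hence the rescaled measures converge vaguely to a measure $\nu_O$, and $\nu_O(K_1)>0$. By (8.2), the claim holds for $\varphi\in C_c$. A dyadic decomposition, using the bound on $\#(O\cap K_R)$, extends it to $\mathcal S$. ∎

## 9. Proofs of Theorems A, B and D

We need a standard device for removing smooth cutoffs.

**Lemma 10.** *Let $\Lambda$ be a positive tempered measure on $\mathbb R$ and let $\Upsilon(T)>0$. Suppose $(w*\Lambda)(T)/\Upsilon(T)\to\int w$ whenever $\hat w\in C_c^\infty$. Then the same holds for every bounded, piecewise continuous, rapidly decreasing $w\ge0$.*

*Proof.* Choose a probability density $\beta$ with $\hat\beta\in C_c^\infty$ and mass at least $1-\eta$ on $[-\eta,\eta]$. Put
$$w_+=(1-\eta)^{-1}\,\beta*\sup_{|u|\le\eta}w(\cdot+u).$$
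Then $w_+\ge w$, $\hat w_+\in C_c^\infty$, and $\int w_+\to\int w$ as $\eta\to0$. This bounds the upper limit by $\int w$. Applying that bound to $w_+-w$ gives the lower limit. ∎

**Proof of Theorem A.** The $\Gamma_0$-orbits $Os_c$ in $\alpha$ are conjugate to each other, so they have the same exponents $(a,b)$. These give the growth of $\alpha$.

Let $\hat w\in C_c^\infty$. In (2.1), elements with $|g|>T^2$ require $n\ge T^2/C$, so their total contribution is negligible. There are $O(T^{2d})$ other elements. Apply Proposition 8 with $N$ large, and then Lemma 9 with $R=\sqrt T$. This gives
$$(w*\Lambda_\alpha)(T)=\Big(C_\alpha\int w+o(1)\Big)\,T^{(a-d)/2}(\log T)^b,$$
where
$$C_\alpha=\frac{2^{-b}}{[\Gamma:\Gamma_0]}\sum_O\int p\,d\nu_O .$$
This constant is positive because $p>0$. If $\alpha$ is finite, then $\nu_O=|O|\,\mathrm{Dirac}_0$.

By Lemma 10 the formula holds for $w=w_0$, whose integral is $1/h$. Now apply (2.2). ∎

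**Proof of Theorem B.** Take $\beta\in\mathcal S(\mathbb R)$ with $\hat\beta=1$ on $[-1,1]$ and $\operatorname{supp}\hat\beta\subset[-2,2]$. Put $w_\lambda=w_0*\lambda\beta(\lambda\,\cdot)$ for $\lambda\ge1$. Fix $N$ and let $\lambda=T^{2N}$. We compare $w_0$ with $w_\lambda$, and then $w_\lambda$ with $w_1$.

First,
$$|w_0-w_\lambda|(t)\le C\,1_{|t|\le\lambda^{-1/2}}+C\lambda^{-1/2}(1+|t|)^{-2}.$$
Bounding $\Lambda_\alpha$ by the sum over all classes and using (H3), we get
$$\big((w_0-w_\lambda)*\Lambda_\alpha\big)(T)=O(T^{-N}).$$

Next let $w=w_\lambda-w_1$. Its Fourier transform $(\hat\beta(\tau/\lambda)-\hat\beta(\tau))/(h+i\tau)$ is supported in $1\le|\tau|\le2\lambda$, and each of its derivatives is bounded uniformly in $\lambda$. So for every $k$,
$$(1+|t|)^k\big(|w(t)|+|w'(t)|\big)\le C_k\lambda^2 .$$
The errors in (2.1) and (8.1) are therefore negligible for this $w$. So are the terms with $n\le T/(2\max r)$ in $\mathcal RF_v=\frac12\sum_n\mathcal M^nF_v$.

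For larger $n$, the relevant frequencies satisfy $1\le|\tau|\le Cn^{2N}$, and $\|(\hat F_v)_\tau\|_\theta\le C\mu[v]$. Lemma 1(c) with $\eta=1/(8N)$ and Lemma 2 show that $\mu[v]^{-1}\|\mathcal M_\tau^n(\hat F_v)_\tau\|_\infty$ is negligible in $n$. Integrating in $\tau$ and summing over $n$ and $v$, we find that $(w*\Lambda_\alpha)(T)$ is negligible.

Since $N$ was arbitrary,
$$(w_0*\Lambda_\alpha)(T)=\sum_{g\in\alpha}Z_{w_1}(g,T)+\text{negligible}.$$
For fixed $g$, apply Proposition 8 and expand each $p_{j,c}(\delta_\varepsilon g_0)$ in powers of $\varepsilon$. This gives a single asymptotic series for $T^{d/2}Z_{w_1}(g,T)$, valid for both $\varepsilon=T^{-1/2}$ and $\varepsilon=-T^{-1/2}$. Its odd coefficients therefore vanish. Repeated integration by parts in (2.2) completes the proof. ∎

**Proof of Theorem D.** Let $\hat\Sigma$ be the two-sided shift, and put $S(x,g,t)=(\sigma x,g\psi(x),t-r(x))$. The coding map from $(\hat\Sigma\times\Gamma\times\mathbb R)/S$ to $\tilde M$ is continuous and proper. It carries translation in $t$ to the flow, and the measure $\mu\times\text{counting}\times dt/\int r\,d\mu$ to $\tilde m$.

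So $u$ and $v$ pull back to $\sum_nu_1\circ S^n$ and $\sum_nv_1\circ S^n$, with $u_1,v_1$ continuous and compactly supported. By linearity, assume that $u_1,v_1\ge0$.

Suppose first that they depend on $x$ only through its future. Put $F(x,g,t)=u_1(x,g,-t)$. For large $T$, unfolding shows that the correlation equals
$$\frac1{\int r\,d\mu}\sum_g\iint\mathcal RF(x,g,T-t)\,v_1(x,g,t)\,d\mu\,dt .$$
For $F\in\mathcal F_A$, Theorem 7 shows that $T^{d/2}$ times this expression tends to
$$\frac{p(0)\,I(F)\,I(v_1)}{[\Gamma:\Gamma_0]\,(\int r\,d\mu)^2},$$
which is the asserted limit. Lemma 10 extends this to $F$ the indicator of a product of a cylinder, a point and an interval. Approximation from above and below extends it to all continuous compactly supported $F$.

Replacing $u_1,v_1$ by $u_1\circ S^k,v_1\circ S^k$ does not change $u,v$. This handles functions depending only on the coordinates $x_i$ with $i\ge-k$. A last approximation from above and below gives the general case. ∎
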